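\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Cay}{Cay}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}
\title[Classical groups and elements of small degree]{On the diameter of Cayley graphs of classical groups with generating sets containing an element of small degree}
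\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Babai conjectured that every connected Cayley graph of a non-abelian finite simple group $G$ has diameter $(\log|G|)^{O(1)}$. We prove this for every classical group of dimension $n$, over every finite field, when the generating set contains an element $g\ne1$ such that $g-1$ has rank at most $n^c$. Here $c>0$ is an absolute constant. Earlier results required a transvection, and so did not apply to the simple orthogonal groups.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ generate the finite group $G$. The diameter of the Cayley graph $\Cay(G,X)$ is the least $d$ such that all elements of $G$ are words of length at most $d$ in $X\cup X^{-1}$. The following is due to Babai \cite{BS}.

\begin{conj}
Every generating set $X$ of a non-abelian finite simple group $G$ satisfies $\diam(\Cay(G,X))\le(\log|G|)^{O(1)}$.
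\end{conj}

After Helfgott's work \cite{He} on $\mathrm{PSL}(2,p)$, the case of bounded rank was settled in full.

\begin{thm}[Pyber--Szab\'o \cite{PS}, Breuillard--Green--Tao \cite{BGT}]\label{thm:rank}
The conjecture holds for the simple groups of Lie type of any fixed rank, with constants depending on the rank.
\end{thm}

In unbounded rank the conjecture is open; see \cite{EMST} for a recent account. For alternating groups a quasipolynomial bound is known \cite{HS}. For classical groups of dimension $n$ over $\FF_q$, the best general bound is $q^{O(n\log^2n)}$ \cite{HMPQ}. This is improved in \cite{BDH} for untwisted groups of large characteristic.

The \emph{degree} $\deg g$ of a linear map $g$ is the rank of $g-1$. Motivated by a theorem of Babai, Beals and Seress \cite{BBS} on permutations of small support, Pyber proposed three steps towards the conjecture (see \cite{EJ}):
\begin{enumerate}
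\item find a short word $\ne1$ of degree at most $(1-\varepsilon)n$;
\item from such an element, obtain one of minimal degree;
\item from an element of minimal degree, obtain the whole group.
\end{enumerate}
Halasi \cite{Ha} carried out step (3) for $\SL(n,p)$. Garonzi, Halasi and Somlai \cite{GHS} did so for linear, unitary and symplectic groups with $q$ odd, apart from some cases with $q=9$ or $81$. Eberhard removed the restrictions on $q$.

\begin{thm}[Eberhard \cite{E}]\label{thm:E}
Let $V=\FF_q^n$, and let $G$ be a quasisimple group $\SL(V)$, $\SU(V)$ or $\Sp(V)$. If the generating set $X$ contains a transvection, then $\diam(\Cay(G,X))\le(n\log q)^{O(1)}$.
\end{thm}

Eberhard also treats the full orthogonal groups in characteristic $2$. He leaves open the groups $\Omega(V)$, which contain no transvections. We know of no earlier polynomial bound in step (2) for arbitrary generators, even starting from degree $2$. Our main result is as follows.

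\begin{thm}\label{thm:main}
There are absolute constants $c,C>0$ with the following property. Let $V=\FF_q^n$, and let $G$ be a quasisimple group $\SL(V)$, $\SU(V)$, $\Sp(V)$ or $\Omega(V)$. If a generating set $X$ of $G$ contains an element $g\ne1$ with $\deg g\le\max(2,n^c)$, then
\[\diam(\Cay(G,X))\le(n\log q)^C.\]
\end{thm}

The bound passes to $G/Z(G)$. Thus step (3) is now complete for all classical groups, and step (2) holds for degrees up to $n^c$, uniformly in $q$.

\begin{rem}
One would like to replace $n^c$ by $(1-\varepsilon)n$, and we have not been able to do so. Our argument puts subspaces of dimension $(\deg g)^{O(1)}$ in general position, so it stops at a small power of $n$. We make no attempt to optimise $c$.
\end{rem}

Fix $q$ and let $n\to\infty$. With probability tending to $1$, three random elements generate $G$ \cite{KL}, and some word of length $n^{O(\log q)}$ in them has degree $1$ or $2$ \cite[Theorem 1.1]{EJ}. Hence the result on three random generators in \cite{GHS,E} extends to the remaining family.

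\begin{cor}
Fix $q$, and let $X$ consist of three independent uniform elements of $G=\Omega(V)$. Then $\diam(\Cay(G,X))\le n^{O(\log q)}$ with probability tending to $1$ as $n\to\infty$.
\end{cor}

We describe the proof of Theorem \ref{thm:main}. Consider the subspaces built by sums and intersections from the supports of short elements of small degree. At a radius where balls grow slowly, each such subspace is cut out by short elements acting on it as scalars. This replaces a complicated description of the subspace by a simple one. We can therefore carry out a long ring computation with subspaces, and it ends with a line. A commutator then has degree at most $2$.

Several ingredients have well-known models. Lemma \ref{lem:escape} is a linear form of escape from subvarieties \cite{EMO}, and Lemma \ref{lem:count} is an inequality of Larsen--Pink type \cite{LP}. Minimising a submodular function is familiar from \cite{Pe}. Encoding ring operations by subspaces goes back to von Staudt and von Neumann \cite{vN}, and lowering the degree by a commutator is the idea of \cite{BBS}. The last two subsections follow \cite{GHS,E} in applying Theorem \ref{thm:rank} to subgroups of bounded rank. They also use Theorem \ref{thm:E} and a theorem of Guralnick and Saxl, which depends on the classification of finite simple groups.

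\section{Preliminaries}

We keep the notation of Theorem \ref{thm:main}, and assume $1\in X=X^{-1}$. Put $F=\FF_q$ and $p=\operatorname{char}F$. Logarithms are to base $2$.

Let $R=n^c$. A number is \emph{small} if it is at most $R^{O(1)}$, with an implied constant independent of $c$. Only finitely many such bounds occur, and we fix $c$ so that all of them are at most $n^{1/200}$. A length is \emph{short} if it is $(n\log q)^{O(1)}$. An element, a set or a random element is \emph{short} if it lies in $X^k$ for a short $k$. By Theorem \ref{thm:rank} and Schreier's lemma, we may assume that $n$ exceeds any given constant. In particular $\deg g\le R$ and $\log n\le R$.

\subsection{Classical groups}
The invariant form, if there is one, is non-degenerate and is written $(\ ,\ )$. A quadratic form is written $Q$. Odd-dimensional orthogonal groups in characteristic $2$ are regarded as symplectic groups.

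We use Witt's lemma in the following form: an isometry between subspaces of dimension at most $n/4$ extends to an element of $G$. For $\SL(V)$ the analogue concerns independent vectors and independent functionals with prescribed pairings. Counting the points of a quadric or Hermitian variety in a hyperplane shows that
\begin{equation}\label{eq:third}
|\{z\in G:\varphi zx\ne0\}|\ge|G|/3\qquad(0\ne\varphi\in V^*,\ 0\ne x\in V).
\end{equation}
Here functionals are row vectors, so $z$ acts on $V^*$ by $\varphi\mapsto\varphi z^{-1}$. Everything we prove about $V$ has a dual version for $V^*$.

For $z\in G$ put $U(z)=(z-1)V$ and $\Phi(z)=V^*(z-1)$. Both have dimension $\deg z$. We abbreviate
\[r=\deg g,\qquad a=g-1,\qquad U=U(g),\qquad\Phi=\Phi(g).\]

\begin{lem}\label{lem:prod}
If the $U(c_1),\dots,U(c_t)$ are independent and so are the $\Phi(c_i)$, then $U(c_1\cdots c_t)=\bigoplus_iU(c_i)$. Moreover, the product and the subspaces $U(c_i)$ determine the $c_i$.
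\end{lem}
\begin{proof}
We have $c_1\cdots c_t-1=\sum_i(c_i-1)c_{i+1}\cdots c_t$, and the $i$-th summand has image $U(c_i)$. So we can read off $c_t,c_{t-1},\dots$ in turn. Also the kernel of this map is $\bigcap_i\ker(c_i-1)$, which has codimension $\sum_i\deg c_i$.
\end{proof}

\subsection{Finding short elements}
\begin{lem}\label{lem:escape}
Let $\mathcal F$ be a $d$-dimensional space of functions $G^t\to F$ which is invariant under left translations. Then no non-zero member of $\mathcal F$ vanishes on $(X^d)^t$.
\end{lem}
\begin{proof}
The functions vanishing on $(X^j)^t$ form a descending chain of subspaces. Two consecutive terms agree for some $j\le d$. That term is translation invariant, so it is zero.
\end{proof}

In particular, $X^nx$ spans $V$ for each $x\ne0$. Similarly, the elements $zgz^{-1}$ with $z\in X^{n^2}$ span the same space of matrices as the whole class of $g$.

\begin{lem}\label{lem:span}
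The space $\End(V)$ is spanned by a set $\cB$ of products of $O(r^2)$ elements $zgz^{-1}$ with $z\in X^{n^2}$. In particular, the members of $\cB$ are short and have small degree.
\end{lem}
\begin{proof}
Write $V=S\oplus S'$, orthogonally if there is a form, so that $U\le S$, $g$ is trivial on $S'$, and $r+10\le\dim S=O(r)$. The classical group of $S$ is absolutely irreducible on $S$ and is generated by conjugates of $g$. So products of at most $(\dim S)^2+1$ of these conjugates span an algebra containing $\End(S)\oplus0$. By Witt's lemma, every map of rank one is $G$-conjugate to a member of $\End(S)\oplus0$. Now apply the preceding remark to each factor.
\end{proof}

Call a random element $u$ \emph{$k$-invariant} if, for all $z\in X^k$, the laws of $uz$ and $zu$ are within total variation distance $n^{-20}$ of the law of $u$.

\begin{lem}\label{lem:folner}
For each $k\ge1$ there is an $m$ with $k\le m\le k(n\log q)^{O(1)}$ such that a uniform element of $X^m$ is $k$-invariant.
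\end{lem}
\begin{proof}
Since $|G|\le q^{n^2}$, some $m$ in this range has $|X^{m+k}|\le(1+n^{-20})|X^m|$.
\end{proof}

\section{Moving subspaces into general position}

We show here that short random words put subspaces in general position. We begin with a single matrix coefficient.

\subsection{Non-vanishing of matrix coefficients}
\begin{lem}\label{lem:spread}
There is a short random element $w_0$ with $\PP(\varphi w_0x\ne0)\ge R^{-6}$ for all non-zero $\varphi\in V^*$ and $x\in V$.
\end{lem}
\begin{proof}
Put $\delta=R^{-6}$ and $N=R^3$. By Lemma \ref{lem:folner}, choose an $n^6$-invariant $u\in X^m$ and a $(2m+1)$-invariant $u'$, both short. Let $u_1,u_2,\dots$ be copies of $u$, with all these variables independent. Suppose that $w_0=u_1^{-1}u_2u'$ fails. Conditioning on some of its factors gives non-zero $\varphi_i,x_i$ with
\[\PP(\varphi_1u_1^{-1}u_2x_1\ne0)<\delta,\qquad\PP(\varphi_2u'x_2\ne0)<\delta.\]
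We use the following observation and its dual.
\begin{itemize}
\item[$(*)$] If $y$ is a conjugate of $g$ and $x\ne0$, then $U(y)$ lies in the span of $2r$ vectors of the form $zx$ or $yzx$, with $z\in X^n$.
\end{itemize}

For an element or subspace $\Psi$ of $V^*$, let $\pi(\Psi)=\PP(\Psi uU\ne0)$. Put $y_i=u_igu_i^{-1}$ and $\chi=\varphi_2u'$. By $(*)$ and the invariance of $u$ and $u'$,
\[\EE\,\pi(\Phi(y_i))\le5r^2\delta,\qquad\EE\,\pi(\chi)\le3r\delta.\]
Call $y_i$ \emph{good} if $\pi(\Phi(y_i))\le1/(100N)$. This holds with probability $1-o(1)$. Define a measure on $V^*\setminus\{0\}$ by
\[\nu(A)=\EE\big(1_A(\chi)\,2^{-N\pi(\chi)}\big).\]
Its total mass is at least $1/2$, by Jensen's inequality.

Let $z\in X^{n^6}$, or let $z=y_i^{\pm1}$ with $y_i$ good. Then $|\pi(\varphi z)-\pi(\varphi)|\le1/(100N)$ for all $\varphi$. In the first case this follows from the invariance of $u$, and in the second from $\varphi z-\varphi\in\Phi(y_i)$. By the invariance of $u'$,
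\begin{equation}\label{eq:nu}
\nu(Az)\le1.01\,(\nu(A)+n^{-20}).
\end{equation}

Let $\Sigma(x)=\{\varphi:\varphi x\ne0\}$. Choose $x_0\ne0$ minimising $\omega=\nu(\Sigma(x_0))$. Since $n$ vectors from $X^nx_0$ span $V$, \eqref{eq:nu} gives $\omega\ge1/(3n)$. Put $A_i=\{\varphi:\varphi U(y_i)\ne0\}$. For good $y_i$, $(*)$ and \eqref{eq:nu} give $\nu(A_i)\le3r\omega$. Averaging over $y_j$, where $j\ne i$, we get
\[\EE\,\nu(A_i\cap A_j)=\int_{A_i}\pi\,d\nu\le\frac{3\log n}{N}\,\nu(A_i)+n^{-3}=o(\omega).\]
So we can fix good $y_1,\dots,y_9$ with $\nu(A_i\cap A_j)=o(\omega)$ for all $i\ne j$.

Pick $0\ne\psi_i\in\Phi(y_i)$. By \eqref{eq:third}, some $z\in G$ has $\psi_izx_0\ne0$ for three indices, say $i=1,2,3$. Lemma \ref{lem:escape}, applied to cubic forms in the matrix entries, lets us take $z\in X^{n^6}$. Then $x=zx_0$ satisfies $\nu(\Sigma(x))\le1.02\,\omega$.

For $i\le3$ the vector $y_ix-x$ is non-zero. As $A_iy_i=A_i$, we have
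\[\Sigma(y_ix-x)\subseteq(\Sigma(x)\cap A_i)\cup(\Sigma(x)\cap A_i)y_i^{-1}.\]
The minimality of $\omega$ and \eqref{eq:nu} give $\nu(\Sigma(x)\cap A_i)\ge0.49\,\omega$. Hence $\nu(\Sigma(x))\ge1.47\,\omega-o(\omega)$, a contradiction.
\end{proof}

\subsection{Separating two subspaces}
\begin{thm}\label{thm:gp}
There is a short $\ell\ge n^2$ such that $\cB\subseteq X^\ell$ and a uniform element $w\in X^\ell$ satisfies
\[\PP(wA\cap B\ne0)\le R^{O(1)}\,\frac{\dim A}{\codim B}\]
whenever $A,B$ are both subspaces of $V$, or both of $V^*$, and $B$ is proper.
\end{thm}
\begin{proof}
Choose $w$ to be $k$-invariant, where $k$ is short and bounds the lengths of the elements used below and in the dual argument. Note that $w^{-1}$ has the same law as $w$. So it suffices to take non-zero $A\le V^*$ and $W\le V$, and to bound the probability $\epsilon$ that some non-zero member of $Aw$ vanishes on $W$.

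For $W'\le V$, let $\rho(W')$ be the expected dimension of the restriction of $Aw$ to $W'$. The function $\rho$ is monotone and submodular, and $|\rho(zW')-\rho(W')|\le n^{-19}$ for $z\in X^k$. Put $\lambda=2\dim A/\dim W$. Let $W_0\le W$ minimise $\rho(W_0)-\lambda\dim W_0$. The value at $W$ is negative, so $W_0\ne0$. Since $W_0\cap zW_0$ has codimension at most $\deg z$ in $W_0$, minimality gives
\[\rho(W_0+zW_0)-\rho(W_0)\le\rho(zW_0)-\rho(W_0\cap zW_0)\le\lambda\deg z+n^{-19}.\]

Let $y=w_0gw_0^{-1}$ for any value of the element $w_0$ in Lemma \ref{lem:spread}. As $\cB W_0$ spans $V$, there are $z_1,\dots,z_r\in\cB$ with $w_0U=U(y)\le\sum_i(z_iW_0+yz_iW_0)$. By submodularity,
\[\rho(W_0+w_0U)-\rho(W_0)\le R^{O(1)}\lambda.\]
On the other hand, a non-zero functional in $Aw$ which vanishes on $W$ is non-zero on $w_0U$ with probability at least $R^{-6}$ over $w_0$. So the average of the left side is at least $R^{-6}\epsilon$.
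\end{proof}

From now on $\ell$ and $w$ are as in Theorem \ref{thm:gp}.

\begin{cor}\label{cor:displace}
If $E,E'\le V$ have small dimension, then there is a short $y$ of small degree such that $y-1$ is injective on $E$ and $U(y)\cap E'=0$.
\end{cor}
\begin{proof}
By Theorem \ref{thm:gp} and Lemma \ref{lem:prod}, for any small $M$ some product $y_0$ of $M$ short conjugates of $g$ has degree $Mr$. Choose $M$ so that $\PP(E\cap w\ker(y_0-1)\ne0)\le1/2$. Since $\PP(wU(y_0)\cap E'\ne0)=o(1)$, some $y=wy_0w^{-1}$ works.
\end{proof}

\section{The proof of the main theorem}

The first four subsections produce a short element of degree $1$ or $2$. The last two obtain the whole group from it.

\subsection{Counting the conjugates of $g$}
Let $\sigma(k)=\log|\{zgz^{-1}:z\in X^k\}|$.

\begin{lem}\label{lem:count}
For $k\ge\ell$ we have $\sigma(k)\le41\,n^{-0.9}\log|X^{nk}|$.
\end{lem}
\begin{proof}
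Put $t=\lceil n^{0.9}\rceil$, and let $c_1,\dots,c_t$ belong to the set being counted. Take independent copies $w_{il}$ of $w$, for $i\le t$ and $l\le40$. Put
\[\Pi_l=\prod_{i=1}^tw_{il}c_iw_{il}^{-1}\in X^{nk},\qquad W_l=\sum_{i=1}^tw_{il}U(c_i).\]
By Theorem \ref{thm:gp}, with probability $1-o(1)$ Lemma \ref{lem:prod} applies to all forty products, and then $U(\Pi_l)=W_l$.

Fix $i$ and $l\ne l'$. The intersection $w_{il}^{-1}W_l\cap w_{il'}^{-1}W_{l'}$ contains $U(c_i)$. It is larger only if $w_{il}^{-1}\sum_{j\ne i}w_{jl}U(c_j)$ meets $w_{il'}^{-1}W_{l'}$ non-trivially. This has probability at most $R^{O(1)}t/n\le n^{-1/20}$. Using twenty disjoint pairs $l,l'$, we find that $U(c_i)=\bigcap_lw_{il}^{-1}W_l$ with probability at least $1-1/n$.

Hence some fixed choice of the $w_{il}$ satisfies all these conditions for at least half of the tuples $(c_i)$. By Lemma \ref{lem:prod}, such a tuple is determined by $(\Pi_1,\dots,\Pi_{40})$. Thus $t\sigma(k)-1\le40\log|X^{nk}|$.
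\end{proof}

Since $g$ is not central, $\sigma(\ell)\ge1$. So $\log|X^{n\ell}|\ge n^{0.9}/41$.

\subsection{Stabilising definable subspaces}
A \emph{pair} is a couple $(W,\Psi)$ of subspaces $W\le V$ and $\Psi\le V^*$. Sums, intersections and the action of $G$ are taken componentwise. Write $D(z)=(U(z),\Phi(z))$.

\begin{defin}
A pair is \emph{definable over $X^k$ with size $N$} if it is the value of an expression in $+$ and $\cap$ whose arguments are pairs $D(z)$ with $1\ne z\in X^k$, and the degrees of these $z$, counted with multiplicity, add up to at most $N$. We allow the empty expression, with value $(0,0)$. The same terminology applies to each component of such a pair.

An integer $k\ge n\ell$ is \emph{slow} if $\log|X^{n^6k}|\le n^{1/20}\log|X^k|$.
\end{defin}

Translating by $z\in X^{k'}$ preserves the size and replaces $k$ by $k+2k'$. The next proposition is the main step of the proof.

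\begin{prop}\label{prop:closed}
Let $k$ be slow, and let $T=(T_1,T_2)$ be definable over $X^k$ with size $n^{1/100}$. Let $S\le V$ have dimension at most $n^{1/100}$, and let $v\in S\setminus T_1$. Then there are $z\in X^{n^4k}$ and $\lambda\in F^\times$ such that
\[zx=\lambda x\quad(x\in T_1),\qquad\varphi z=\lambda\varphi\quad(\varphi\in T_2),\qquad zv\notin S.\]
The dual statement also holds.
\end{prop}
\begin{proof}
Let $c_1,\dots,c_N$ be the elements used to define $T$, so $N\le n^{1/100}$. Put $c_0=1$, $h=\log|X^k|$ and $d=\lceil n^{0.8}\rceil$.

\medskip\noindent\textbf{Step 1: submodular functions.}
For a pair $P=(W,\Psi)$ with non-zero components, let $C(P)$ be the group of all $z\in G$ for which there is a $\lambda$ with $zx=\lambda x$ on $W$ and $\varphi z=\lambda\varphi$ on $\Psi$. Equivalently, $C(P)$ is the centraliser of $W\otimes\Psi\le\End(V)$.

Let $Z$ be uniform in $X^k$, and let $j_0(P)$ be the Shannon entropy of the coset $ZC(P)$. Suppose $P\cap P'$ has non-zero components. Then $C(P+P')=C(P)\cap C(P')$, and $C(P\cap P')$ contains both $C(P)$ and $C(P')$. Submodularity of entropy gives
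\begin{equation}\label{eq:sub}
j_0(P+P')+j_0(P\cap P')\le j_0(P)+j_0(P').
\end{equation}
Let $\zeta=c_iw\in X^{2k}$, with $i$ uniform in $\{0,\dots,N\}$ and independent of $w$. Define
\[j_{L+1}(P)=\EE\,j_L(\zeta P),\qquad J_L(W,\Psi)=j_L(W,\Psi)+\frac{hd}{\dim W}+\frac{hd}{\dim\Psi}.\]
Each $j_L$ satisfies \eqref{eq:sub}. Let $\mu_L$ be the minimum of $J_L$. As $J_{L+1}(P)$ is an average of values of $J_L$, we have $0\le\mu_L\le\mu_{L+1}$.

\medskip\noindent\textbf{Step 2: $\mu_L\le3h/100$ for $L\le n^3$.}
By Theorem \ref{thm:gp}, there are conjugates $y_1,\dots,y_{100d}$ of $g$ by elements of $X^\ell$ for which the sum $P_1=\sum_iD(y_i)$ is direct. Write $b_i=y_i-1$. The space $U(y_i)\otimes\Phi(y_1)=b_i\End(V)b_1$ is spanned by $r^2$ maps $b_izb_1$ with $z\in\cB$. The same holds with $1$ and $i$ interchanged. An element commuting with all the $y_i$ and all these $z$ lies in $C(P_1)$.

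So $C(P_1)$ contains the centraliser of a set of $R^{O(1)}d$ conjugates of $g$ by elements of $X^\ell$. Now $j_L(P_1)$ is at most the logarithm of the number of left cosets of $C(P_1)$ meeting $X^{k+2kL}$. By Lemma \ref{lem:count} and the slowness of $k$,
\[j_L(P_1)\le R^{O(1)}d\,\sigma(4n^3k)\le R^{O(1)}n^{-1/20}h\le h/100.\]
Hence $J_L(P_1)\le3h/100$.

\medskip\noindent\textbf{Step 3: the dimensions of a minimiser.}
Let $1\le L\le n^3$. By Step 2, both components of a minimiser of $J_L$ have dimension at least $30d$. We claim that both have codimension greater than $n^{1/2}$.

Suppose that a component of a pair $P$ has codimension at most $n^{1/2}$, and let $\zeta'$ be an independent copy of $\zeta$. Apply Theorem \ref{thm:gp} to annihilators. With probability $1-o(1)$, the corresponding components of $\zeta P$ and $\zeta'P$ span the whole space. They also intersect non-trivially. Then $C(\zeta P)\cap C(\zeta'P)=Z(G)$, so
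\[j_0(\zeta P)+j_0(\zeta'P)\ge h-\log n.\]
Since $h\ge n^{0.9}/41$, we get $j_1(P)\ge h/3$ for all such $P$. Therefore $j_L(P)\ge h/3$, and the claim follows from Step 2.

\medskip\noindent\textbf{Step 4: a near-minimiser in general position.}
Choose $1\le L<n^3$ with $\mu_{L+1}-\mu_L\le h/n^3$, and let $P_0$ minimise $J_{L+1}$. Put $\Delta=J_L-\mu_L\ge0$. Then $\EE\,\Delta(\zeta P_0)\le h/n^3$. By Markov's inequality, with probability at least $1/2$ the pair $P=wP_0=(W,\Psi)$ satisfies
\begin{equation}\label{eq:seeds}
\Delta(c_iP)\le h/n^2\qquad(0\le i\le N).
\end{equation}
Put $A=S+\sum_iU(c_i)$ and $A^*=\sum_i\Phi(c_i)$. By Step 3 and Theorem \ref{thm:gp}, with probability $1-o(1)$ we have
\begin{equation}\label{eq:generic}
A\cap W=A\cap\Psi^\perp=0,\qquad A^*\cap\Psi=A^*\cap W^\perp=0,
\end{equation}
where $\perp$ denotes the annihilator. Fix $P$ satisfying \eqref{eq:seeds} and \eqref{eq:generic}. Then $(c_i-1)W=U(c_i)$, and dually, so
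\[P+c_iP=P+D(c_i).\]
Moreover, $T'\mapsto P+T'$ preserves sums and intersections of pairs $T'\le(A,A^*)$.

\medskip\noindent\textbf{Step 5: conclusion.}
Consider pairs whose dimensions are within $n^{1/100}$ of those of $P$. In this range, the second derivative of $x\mapsto hd/x$ is at most $2hd/(29d)^3$. So \eqref{eq:sub} gives
\[\Delta(P'+P'')+\Delta(P'\cap P'')\le\Delta(P')+\Delta(P'')+hn^{-1.58}\]
when all four pairs are in the range. Apply this first to each $P+c_iP$, and then along the expression defining $T$. As $\Delta\ge0$, we obtain $\Delta(P+T)\le hn^{-1.5}$.

Let $P'=P+T$ and $P''=P'+(\langle v\rangle,0)$. By \eqref{eq:generic}, $v\notin W+T_1$. Since $\Delta(P'')\ge0$,
\[j_L(P'')-j_L(P')\ge hd/n^2-hn^{-1.5}>0.\]
Thus $j_0(xP'')>j_0(xP')$ for some $x\in X^{2kL}$. This means that $z_1^{-1}z_2\in C(xP')\setminus C(xP'')$ for some $z_1,z_2\in X^k$. Conjugating by $x^{-1}$, we get $z\in X^{n^4k}$ in $C(P')\setminus C(P'')$.

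Let $\lambda$ be the scalar of $z$ on $P'$. The vector $zv-\lambda v$ is non-zero and is annihilated by $\Psi$. By \eqref{eq:generic} it is not in $S$, so $zv\notin S$.
\end{proof}

\begin{cor}\label{cor:reset}
Let $k$ be slow, and let $T\le S\le V$ be definable over $X^k$ with sizes $n^{1/100}$ and $N_0\le n^{1/100}$ respectively. Then $T$ is definable over $X^{n^6k}$ with size $N_0(N_0+1)$.
\end{cor}
\begin{proof}
For each $v\in S\setminus T$, the proposition gives $z\in X^{n^4k}$ with $T\le z^{-1}S$ and $v\notin z^{-1}S$. So $T$ is the intersection of $S$ with at most $\dim S\le N_0$ such translates of $S$.
\end{proof}

\subsection{Computing with subspaces}
\begin{prop}\label{prop:lines}
For some short $k$, the space $U$ is spanned by $r$ lines which are definable over $X^k$ with small size. The same holds for $\Phi$.
\end{prop}
\begin{proof}
By duality it suffices to treat $U$. Choose $z_1,\dots,z_{r^2}\in\cB$ so that the maps $az_i|_U$ span $\End(U)$. Let $Y=\{g,z_1,\dots,z_{r^2}\}$ and $E=\sum_{z\in Y}U(z)$. Then $E$ is $Y$-invariant and $aE=U$.

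By Corollary \ref{cor:displace}, choose short $y_1,y_2$ of small degree such that each $y_i-1$ is injective on $E$ and the sum $E+U(y_1)+U(y_2)$ is direct. Let $\iota_0$ be the identity on $E$, and let $\iota_i=(1-y_i)|_E$ for $i=1,2$. Put $E_i=\iota_iE$. For $\xi\in\End(E)$ and $i\ne j$, define
\[\Gamma_{ij}(\xi)=\{\iota_ix-\iota_j\xi x:x\in E\},\qquad\Gamma(\xi)=\Gamma_{10}(\xi).\]
For $\{i,j,l\}=\{0,1,2\}$, direct substitution gives
\begin{align*}
\Gamma_{ij}(\eta\xi)&=\big(\Gamma_{il}(\xi)+\Gamma_{lj}(\eta)\big)\cap(E_i+E_j),\\
\Gamma_{ij}(\xi+\eta)&=\Big(\big((\Gamma_{ij}(\xi)+E_l)\cap(\Gamma_{il}(1)+E_j)\big)+\Gamma_{lj}(\eta)\Big)\cap(E_i+E_j).
\end{align*}
For $i=1,2$ we have $E_i=(E+y_iE)\cap U(y_i)$ and $\Gamma_{0i}(1)=\Gamma_{i0}(1)=y_iE$. So all the $E_i$ and $\Gamma_{ij}(1)$ are definable with small size over a short ball. Taking $\xi=1$ or $\eta=1$ in the first formula allows us to change indices. It follows that $\Gamma(\xi+\eta)$ and $\Gamma(\eta\xi)$ have expressions which use each of $\Gamma(\xi)$ and $\Gamma(\eta)$ once, together with $O(1)$ of these fixed subspaces.

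For $z\in Y$, put $\beta_z=(z-1)\iota_1\in\End(E)$. Then
\[\Gamma(-\beta_z)=zE_1,\qquad\Gamma(z|_E-\beta_z)=z\Gamma(1).\]
Let $\cR$ be the ring generated by $1$, $2$ and all the $-\beta_z$ and $z|_E-\beta_z$. It contains every $z|_E$ with $z\in Y$. Choose a short $k_0\ge n\ell$ and a small $N_0$ such that the following are all definable over $X^{k_0}$ with size $N_0$: the subspaces $\Gamma(\xi)$ for the generators $\xi$, the fixed subspaces above, and $S=E+E_1$. Put $N_1=N_0(N_0+1)$ and $k_i=n^{6i}k_0$.

We claim that every $\Gamma(\xi)$ with $\xi\in\cR$ is definable with size $N_1$ over a short ball. Over $\FF_p$, the ring $\cR$ is spanned by products of at most $n^2\log q$ generators. Writing coefficients in binary, we see that $\xi$ is a sum of at most $M$ products of at most $M$ generators, where $M=(n\log q)^{O(1)}$. So $\xi$ is computed by a tree of depth $O(\log(n\log q)/\log n)$, each node of which is a sum or a product of at most $n^{1/300}$ inputs.

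Suppose that the inputs at one level of the tree are definable with size $N_1$ over $X^{k_i}$, and that $k_i$ is slow. The outputs are then definable with size $O(n^{1/300}N_1)\le n^{1/100}$. They lie in $S$, so by Corollary \ref{cor:reset} they are definable with size $N_1$ over $X^{k_{i+1}}$. Thus each slow $k_i$ takes us up one level.

Each $k_i$ which is not slow multiplies $\log|X^{k_i}|$ by more than $n^{1/20}$. As $\log|G|\le n^2\log q$, there are only $O(\log(n\log q)/\log n)$ such indices. So the computation ends at some $k_i$ with $i=O(\log(n\log q)/\log n)$. This $k_i$ is short, which proves the claim.

Finally, let $\cR_U$ be the ring generated by $1$ and the $az_i|_U$. It spans $\End(U)$ over $F$. Hence its radical is zero and its centre is a subfield $F_0$ of $F$. By Wedderburn's theorems, $\cR_U$ is a full matrix ring over $F_0$. Extending scalars to $F$ shows that its degree is $r$, and that its diagonal matrix units have rank one on $U$. Their images span $U$. Each of them is the restriction of some $\xi\in\cR$, and its image is
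\[\xi aE=E\cap\big(\Gamma(\xi a|_E)+E_1\big).\qedhere\]
\end{proof}

\subsection{Decreasing the degree to at most two}
\begin{prop}\label{prop:two}
There is a short element of degree $1$ or $2$.
\end{prop}
\begin{proof}
Proposition \ref{prop:lines} gives $2r$ definable pairs of small size. The first components of $r$ of them are lines spanning $U$, and the second components of the other $r$ are lines spanning $\Phi$. Take a maximal subfamily whose sum $T=(T_1,T_2)$ does not contain $(U,\Phi)$.

If none of the first $r$ pairs is omitted, then $U\le T_1$. Otherwise, adding an omitted one gives a pair containing $(U,\Phi)$. In both cases $T_1\cap U$ has codimension at most $1$ in $U$. Likewise $T_2\cap\Phi$ has codimension at most $1$ in $\Phi$.

As in the previous proof, there is a short slow $k$ such that $T$ is definable over $X^k$. Apply Proposition \ref{prop:closed} with $S=U$, or its dual with $S=\Phi$. We obtain a short $z$ which does not preserve $(U,\Phi)$, and so does not commute with $g$. But
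\[zg-gz=(z-\lambda)a-a(z-\lambda),\]
and both terms on the right have rank at most $1$. Thus $1\le\deg[z,g]\le2$.
\end{proof}

We add this element and its inverse to $X$, and call it $g$. If it has degree $1$, then it is a transvection and Theorem \ref{thm:E} applies. So from now on $\deg g=2$.

\subsection{Generating a classical subgroup of bounded rank}
We need the following special case of \cite[Theorem 7.1]{GS}.

\begin{thm}[Guralnick--Saxl]\label{thm:GS}
Let $s>10$, and let $K\le\GL(s,\overline F)$ be finite, irreducible, primitive and tensor-indecomposable. Suppose that $K$ contains an element of degree $1$ or $2$. Then $K$ has a normal subgroup $K_0$ which is either a quasisimple classical group on its natural module, or an alternating group on the non-trivial composition factor of its permutation module.
\end{thm}

\begin{lem}\label{lem:local}
Let $\beta:F\to\FF_p$ be a non-zero additive map. There are short conjugates $g_1=g,g_2,\dots,g_t$ of $g$, with $20\le t=O(1)$, such that $K=\langle g_1,\dots,g_t\rangle$, $a_i=g_i-1$ and $S=\sum_iU(g_i)$ satisfy the following.
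\begin{enumerate}
\item $V=S\oplus C_V(K)$ and $\dim S=2t$.
\item $K$ has a short normal subgroup $K_0$ which is a quasisimple classical group with natural module $S\otimes\overline F$.
\item If $G$ is linear or unitary, then $K$ preserves no non-degenerate bilinear form on $S\otimes\overline F$. Otherwise $\beta(\tr(a_1a_2a_3))\ne0$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $g_i=w_igw_i^{-1}$ and $U_i=w_iU$. The map $a_i:U_j\to U_i$ corresponds to $\theta_{ij}=aw_i^{-1}w_j|_U\in\End(U)$. Put $\tau=\tr(a_1a_2a_3)$ and $\tau'=\tr((g_3^{-1}-1)(g_2^{-1}-1)(g_1^{-1}-1))$. Let $m$ be a large constant and $t_0=m^{10}$. We impose four conditions.
\begin{itemize}
\item[(C1)] The block matrix $(\theta_{ij})_{i,j\le t}$ is invertible.
\item[(C2)] The maps $\theta_{1j}$ and $\theta_{j1}$ are invertible for $2\le j\le t_0$, and the products $\theta_{1i}\theta_{ij}\theta_{j1}$ span $\End(U)$. For $j>t_0$, the block row $(\theta_{ji})_{i\le t_0}$ and the block column $(\theta_{ij})_{i\le t_0}$ have rank $2$.
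\item[(C3)] For all disjoint $m$-subsets $I,J$ of $\{12,\dots,t_0\}$, the block matrix $(\theta_{ij})_{i\in I,j\in J}$ has rank greater than $20$.
\item[(C4)] $\tau\ne\tau'$ in the linear and unitary cases, and $\beta(\tau)\ne0$ otherwise.
\end{itemize}

We first satisfy these conditions in $G$, ignoring lengths. By Witt's lemma, we can prescribe the $\theta_{ij}$ with $i<j\le t_0$ freely, keeping the $U_i$ independent and the $\Phi(g_i)$ independent. If there is a form, then $\theta_{ij}$ and $\theta_{ji}$ determine each other and have equal rank. In the linear case $\theta_{ji}$ is free as well.

Take all $\theta_{1j}$ and $\theta_{j1}$ invertible. Use $\theta_{45},\theta_{67},\theta_{89},\theta_{10,11}$ for the spanning condition. The choice of $\theta_{23}$ gives $\tau$ any value. This secures (C4), because $\tau'=\tau^{\sqrt q}$ in the unitary case, and $\theta_{32}=0$ gives $\tau'=0$ in the linear case. Choose the other blocks uniformly at random. Then (C3) fails with probability at most $t_0^{2m}q^{80m-4m^2}<1$.

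Next we add further conjugates to obtain (C1). Suppose there is a form. Write $\sum_{i\le t_0}U_i=A\perp N$, where $N$ is the radical. By (C3), $\dim A>20$. Embed $A\perp N$ in a non-degenerate space $S$ of even dimension at most $4t_0$. Choose a basis of a complement to $N$ in $S\cap A^\perp$, and split it into pairs $y,y'$. For each pair there are independent $x,x'\in A$ such that $x+y,\,x'+y'$ is isometric to a fixed basis of $U$. These two vectors span $U(g_j)$ for some conjugate $g_j$ of $g$. Now $S=\bigoplus_jU_j$, so (C1) holds. The independence of $x,x'$ gives the last part of (C2).

In the linear case, extend $\sum_iU_i$ and $\sum_i\Phi(g_i)$ to spaces of even dimension in perfect duality. Then make the same construction for vectors and functionals together.

Conditions (C1)--(C3) are guaranteed by the non-vanishing of boundedly many minors. Multiply these by $\tau-\tau'$ or by $\beta(\tau)$. The other factors are polynomials of bounded degree in the entries of the $w_i^{\pm1}$, and $\beta(\tau)$ is a linear combination of at most $\log q$ Galois conjugates of such a polynomial. So the translates of the product span a space of dimension $n^{O(1)}\log q$. By Lemma \ref{lem:escape}, we may take all $w_i$ short. After conjugating, $w_1=1$.

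Now (1) follows from (C1). An invariant non-degenerate bilinear form would force $\tau=\tau'$, so (3) follows from (C4).

For (2), extend scalars to $\overline F$. A non-zero submodule of $S$ meets some $U_j$, by (1). By (C2) it then meets $U_1$, so it contains $U_1$, and so it contains all the $U_i$. Thus $S$ is irreducible. An element of degree $2$ cannot permute the factors of a tensor decomposition of $S$ non-trivially, and it acts as a scalar on any factor of dimension at most $\sqrt{2t}$. So $S$ is tensor-indecomposable.

Suppose that $K$ is imprimitive, or that it is of the alternating type in Theorem \ref{thm:GS}. Then $S$ is a subquotient of a direct sum of blocks permuted by $K$. The blocks have dimension at most $2$, and each $g_i$ acts trivially on all but at most $8$ of them. Indeed, in the imprimitive case some $g_i$ moves a block, and each $g_i$ acts non-trivially on at most $4$ blocks. In the alternating case each $g_i$ is induced by a permutation of degree at most $4$ on the permutation module.

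By the sunflower lemma \cite{ER}, there are $2m$ indices in $\{12,\dots,t_0\}$ whose sets of affected blocks have a common pairwise intersection. Split these indices into $m$-sets $I$ and $J$. The block matrix $(a_ia_j)_{i\in I,j\in J}$ factors through the sum of the common blocks. So it has rank at most $16$, contrary to (C3).

Hence Theorem \ref{thm:GS} gives a classical $K_0$. As $K\le\SL(S)$ normalises $K_0$, both $|K:K_0|$ and $|Z(K_0)|$ are bounded. Schreier's lemma and Theorem \ref{thm:rank} show that $K_0$ is short.
\end{proof}

If $K_0$ is not orthogonal, then it contains a transvection, and Theorem \ref{thm:E} finishes the proof. So we may assume that $K_0=\Omega^\pm(2t,q_1)$, for some $q_1$, every time we apply the lemma.

Each $g_i$ is then a similitude of the form of $K_0$, and it fixes a subspace of dimension greater than $t$. So it is an isometry. By (3), $G$ is neither linear nor unitary. By Schur's lemma, the bilinear form of $K_0$ is proportional to the restriction of $(\ ,\ )$. Therefore $G=\Omega(V)$, or $G=\Sp(V)$ with $q$ even.

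\subsection{Generating the orthogonal group}
A long root element of $K_0$ has the form $1+b$, where $bv=(v,x)y-(v,y)x$ and $\langle x,y\rangle$ is totally isotropic. We replace $g$ by such an element, and apply Lemma \ref{lem:local} again, for every $\beta$.

Each $g_i$ is now unipotent and normalises $K_0$, so it is defined over $\FF_{q_1}$. In particular $\tau\in\FF_{q_1}$, and so $\beta(\FF_{q_1})\ne0$. Since $(v,bv)=0$ and $g$ preserves the quadratic form of $K_0$, the image of $b$ is totally singular for that form. Hence $1+\FF_{q_1}b$ is a long root subgroup of $K_0$, and it is short. As $\beta$ varies, at most $\log q$ of the fields $\FF_{q_1}$ span $F$ additively. Thus $1+Fb$ is short.

Fix one of these groups $K_0$. Its long root subgroups are conjugate, so $1+Fb'$ is short for every long root element $1+b'$ of $K_0$. Choose orthogonal hyperbolic pairs $e_1,f_1,\dots,e_5,f_5$ in the natural module of $K_0$. The lines they span are intersections of subspaces $U(z)$ with $z\in K_0$. So after rescaling we may take these vectors in $V$.

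If $G=\Sp(V)$, we now replace $V$ by the orthogonal module of $\Omega(n+1,q)\cong G$, and replace the $e_i,f_i$ by their unique singular lifts. In both cases $G=\Omega(V)$ for a quadratic space $V$ whose radical contains no non-zero singular vector.

For singular $e\ne0$ and $v\in e^\perp$, let
\[T_{e,v}(x)=x+(x,e)v-(x,v)e-Q(v)(x,e)e.\]
These maps form a group $N_e$, with $T_{e,v}T_{e,v'}=T_{e,v+v'}$. We have $T_{e,v}=T_{v,e}^{-1}$ when $v$ is also singular. Let $S_0=\langle e_1,f_1,\dots,e_5,f_5\rangle$ and $H=\Omega(S_0)$. We have shown that the root subgroups of $H$ for this basis are short. By the Bruhat decomposition, $H$ is short.

\begin{lem}\label{lem:radical}
The group $N_{e_1}$ is short.
\end{lem}
\begin{proof}
Write $v=v_0+v_1$ for the decomposition of a vector in $V=S_0\perp S_0^\perp$. Let $L$ be a short translate of $\langle e_1,e_2\rangle$ which projects injectively to $S_0$, and let $x,y$ be any basis of $L$. The elements $T_{y,\lambda x}$ with $\lambda\in F$ are short.

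The hyperplane $S_0\cap y^\perp$ of $S_0$ is spanned by singular vectors. So it contains a singular $e''$ with $(x,e'')\ne0$. Choose a non-zero singular $e'\in S_0\cap\langle x,y,e''\rangle^\perp$. The element $z=T_{e',e''}\in H$ fixes $y$ and maps $x$ to $x-(x,e'')e'$. Hence
\[zT_{y,\lambda x}z^{-1}T_{y,\lambda x}^{-1}=T_{y,-\lambda(x,e'')e'}.\]
Thus all $T_{e',\lambda y}$ are short. Conjugate by an element of $H$ taking $e'$ to $e_1$, and multiply by an element of $H\cap N_{e_1}$. This shows that all $T_{e_1,\lambda y_1}$ are short.

It remains to see that these $y_1$ span $S_0^\perp$. Let $\varphi\ne0$ be a functional vanishing on $S_0$, and choose $v\in S_0^\perp$ with $\varphi v\ne0$. The space $\langle e_1-Q(v)f_1+v,\,e_2\rangle$ is totally singular, projects injectively to $S_0$, and is not annihilated by $\varphi$. It is a translate of $\langle e_1,e_2\rangle$. By Lemma \ref{lem:escape}, some short translate has the same properties.
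\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Only the case of this subsection remains. By Lemma \ref{lem:radical}, $N_{e_1}$ is short, and so is its $H$-conjugate $N_{f_1}$.

The group $N_e$ is transitive on the singular points not orthogonal to $e$. So a singular point which is not orthogonal to both $e_1$ and $f_1$ can be moved to $\langle e_1\rangle$ or $\langle f_1\rangle$ by an element of $N_{e_1}\cup N_{f_1}$. A singular point orthogonal to both is first made non-orthogonal to $e_1$ by an element of $N_{f_1}$. Therefore the union of all the $N_e$ is short.

Every root subgroup of $G$ lies in some $N_e$. By the Bruhat decomposition, every element of $G$ is a product of $O(n^2)$ root elements. So $G$ is short, as required.
\end{proof}

\end{document}
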